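\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=1.15in]{geometry}
\usepackage{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Ca}{\mathrm{Ca}}
\newcommand{\app}{\theta_{\mathrm{app}}}
\newcommand{\jump}[1]{[\![#1]\!]}
\newcommand{\bu}{{\bf u}}
\newcommand{\bv}{{\bf v}}
\newcommand{\bw}{{\bf w}}
\newcommand{\bn}{{\bf n}}
\newcommand{\bphi}{\boldsymbol{\varphi}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cD}{\mathcal{D}}

\begin{document}

\title[The Cox--Voinov law]{The Cox--Voinov law for Stokes equations with a moving contact line}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We derive the Cox--Voinov law of dynamic wetting from the free boundary Stokes equations. The setting is a meniscus travelling steadily through a planar channel or a circular tube, with Navier slip on the wall, an arbitrary viscosity ratio, and contact angles that need not be small. For capillary numbers below a threshold independent of the slip length $\lambda$, there is at most one nondegenerate symmetric meniscus, and its apparent and microscopic contact angles satisfy $g(\app)=g(\theta_0)+\Ca\ln(1/\lambda)+O(\Ca)$, where $g$ is Cox's function. The meniscus exists whenever $\theta_0$ and the predicted angle stay away from $0$ and $\pi$. The proof rests on an inductive sequence of divergence-free auxiliary functions which capture the singular stress in a slowly opening wedge. It also describes the interface at intermediate scales to every order in $\Ca$, and it identifies the term of order $\Ca$ in the law.
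\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the shape of a meniscus that travels along a capillary when the slip length at the wall is very small. Let $d\in\{2,3\}$ and let $D$ be the unit ball of $\mathbb R^{d-1}$. The capillary is $\mathbb R\times D$, with points $(x,z)$. We write
$$m=d-2,\qquad \rho=|z|,\qquad y=1-\rho .$$
All domains and fields are \emph{symmetric}, that is, invariant under orthogonal transformations of $z$. A vector field thus has two components $u_x$ and $u_y$, along ${\bf e}_x$ and ${\bf e}_y=-z/|z|$.

The interface is a graph $\Gamma=\{x=X(y)\}$ with $X(0)=0$, which meets the wall along the contact line $L=\{x=y=0\}$. It separates a fluid of viscosity $\mu=1$ in $\Omega_1=\{x>X\}$ from a fluid of viscosity $\mu=M\ge0$ in $\Omega_2=\{x<X\}$. Its inclination $\theta(y)\in(0,\pi)$, its unit normal $\nu$ and its total curvature $H$ are given by
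\begin{equation}\label{geom}
X'=\cot\theta,\quad \nu=-\sin\theta\,{\bf e}_x+\cos\theta\,{\bf e}_y,\quad H=\nabla_z\cdot\bn,\quad\text{where }\bn(z):=\cos\theta\,\frac z{|z|}.
\end{equation}
The field $\bn$ determines $\Gamma$. If $M>0$, we put $\Omega=\mathbb R\times D$. If $M=0$, the second fluid is a passive gas. In that case we put $\Omega=\Omega_1$, set the stress in $\Omega_2$ equal to zero, and discard every condition on the velocity in $\Omega_2$. Let $\Sigma$ be the part of $\partial\Omega$ lying on the wall.

In the frame of the meniscus, we consider the free boundary problem
\begin{equation}\label{main}
\begin{cases}
\mu\Delta\bu=\nabla p,\quad\nabla\cdot\bu=0&\text{in }\Omega\setminus\Gamma,\\
u_y=0,\quad u_x-1=\lambda\,\partial_yu_x&\text{on }\Sigma,\\
\jump{\bu}=0,\quad\bu\cdot\nu=0&\text{on }\Gamma,\\
\Ca\,\jump{\sigma[\bu,p]}\nu=H\nu&\text{on }\Gamma,\\
\theta(0+)=\theta_0,\quad\bu-\bu_\infty\in H^1(\Omega).
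\end{cases}
\end{equation}
Here $\sigma[\bu,p]=2\mu e(\bu)-p\mathbb I$, $e(\bu)$ is the symmetric gradient, and $\jump{\cdot}$ is the value in $\Omega_1$ minus the value in $\Omega_2$. The parameters are the slip length $\lambda\in(0,1/16]$, the microscopic contact angle $\theta_0$, and the capillary number $\Ca\neq0$. The last one is the speed of the meniscus times the viscosity of the first fluid, divided by the surface tension. It is positive when the first fluid advances and negative when it recedes. The far field is the Poiseuille flow with zero flux,
$$\bu_\infty=U_\infty{\bf e}_x,\qquad U_\infty=1-\frac{(d+1)(1+2\lambda-\rho^2)}{2+2(d+1)\lambda},\qquad p_\infty=\mu(\Delta_zU_\infty)\,x .$$
We require $\bu\in C^2$ and $p\in C^1$ in each fluid, up to the boundary except on $L$.

Huh and Scriven \cite{HS} observed that without slip the stress near a moving contact line grows like the inverse of the distance, so that the dissipation is infinite. Slip removes this divergence, but the stress still bends the interface at all scales between $\lambda$ and $1$. The angle $\app$ seen at the scale of the tube, as in the experiments of Hoffman \cite{Hof}, therefore depends on the speed. By formal asymptotics, Voinov \cite{V} and Hocking and Rivers \cite{HR} for one fluid, and Cox \cite{Cox} for two, arrived at the law
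\begin{equation}\label{CV}
g(\app)\approx g(\theta_0)+\Ca\ln(1/\lambda),\qquad g(\theta)=\int_0^\theta\frac{d\phi}{f(\phi)} .
\end{equation}
With $\bar\theta=\pi-\theta$, $\Delta_1=\theta^2-\sin^2\theta$ and $\Delta_2=\bar\theta^2-\sin^2\theta$, the positive function $f$ is
\begin{equation}\label{coxf}
f(\theta)=\frac{2\sin\theta\,\big[\Delta_2+2M(\theta\bar\theta+\sin^2\theta)+M^2\Delta_1\big]}{\Delta_2(\theta-\sin\theta\cos\theta)+M\Delta_1(\bar\theta+\sin\theta\cos\theta)} .
\end{equation}
For small angles $g(\theta)\sim\theta^3/9$, which gives the familiar cubic form of the law. Formula \eqref{CV} is the basic relation of the hydrodynamic theory of wetting; see the reviews \cite{BEIMR,SA}. For its formal derivation, see also \cite{HM,Sn,SNK}.

The rigorous results on \eqref{CV} that we know of concern the thin-film equation, a one-dimensional model which presupposes small slopes. Giacomelli and Otto \cite{GO} and Delgadino and Mellet \cite{DM} studied spreading droplets in this model. The results closest to ours are those of Giacomelli, Gnann and Otto \cite{GGO} and of Gnann and Wisse \cite{GW}. They established the cubic law for travelling waves with zero and nonzero microscopic angle, respectively. There the problem is an ordinary differential equation. Kn\"upfer and Vel\'azquez \cite{KV} recently gave a formal account of the vanishing-slip regimes of the same model.

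For the Stokes and Navier--Stokes equations, steady flows with moving contact lines were constructed by Kr\"oner \cite{Kr}, Socolowsky \cite{Soc} and Solonnikov \cite{Sol}. For the evolution problem we refer to Schweizer \cite{Sch}, Guo and Tice \cite{GT}, Guo, Tice and Yang \cite{GTY}, and the references therein. These works keep the slip coefficient fixed. The law \eqref{CV}, however, is about the regime in which $\Ca\ln(1/\lambda)$ is of order one. The meniscus is then far from the static one, and one needs estimates that are uniform in $\lambda$. To our knowledge, neither \eqref{CV} nor the solvability of \eqref{main} has been proved in this regime.

We prove both with a method from a different subject, the concentration of stress between closely spaced rigid inclusions. Dong, Li, Teng and Zhang \cite{DLTZ} construct in the narrow gap a sequence of divergence-free auxiliary functions, each of which cancels the leading error left by its predecessors. They control the remainder pointwise by local energy estimates and rescaled elliptic estimates, following Bao, Li and Li \cite{BLL} and Li and Xu \cite{LX}. In logarithmic polar coordinates about $L$, each fluid in \eqref{main} fills a long strip whose width changes slowly. It can therefore be treated like such a gap.

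We first fix some notation. Let $\alpha\in(0,1)$. For a function $F$ on $D$ and $0<y\le1$, put
$$\|F\|_{k,y}:=\sup_{|z_0|=1-y}\Big(\sum_{i=0}^ky^i\|\nabla^iF\|_{L^\infty}+y^{k+\alpha}[\nabla^kF]_{C^\alpha}\Big),$$
where the norms are taken over $\{|z-z_0|<y/2\}$. Functions on $\Gamma$ and functions of $y$ are regarded as functions on $D$. For a function on $\Omega$ and a point $P$ at distance $y$ from the wall, $\|F\|_{k,P}$ is defined in the same way on the ball of radius $y/2$ about $P$, separately in each fluid. For $0<\delta<\pi/4$ and $A\ge4$, the class of \emph{nondegenerate} interfaces is
$$\cG=\cG(\delta,A):=\big\{\bn\text{ symmetric}:\ |\bn|\le\cos\delta,\ \ \|\bn\|_{2,y}\le A\text{ for }0<y\le1\big\}.$$
These conditions involve neither $\lambda$ nor any smallness, and they allow the curvature to grow like $1/y$. Unless otherwise stated, constants $C$ depend only on $d,M,\alpha,\delta,A$ and on the order $n$ of an expansion. They never depend on $\lambda$, $\Ca$ or $\theta_0$.

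\subsection{The Cox--Voinov law}
The \emph{apparent contact angle} is the angle at which the sphere (the circle, if $d=2$) osculating $\Gamma$ on the axis meets the wall:
$$\cos\app=\kappa:=\frac{H|_{z=0}}{d-1}.$$
We write $x=X_{\rm cap}(y)$ for the spherical cap through $L$ with this contact angle. It corresponds to $\bn=\kappa z$.

\begin{theorem}\label{thm1}
There is $\Ca_0=\Ca_0(d,M,\alpha,\delta,A)>0$ such that, for $0<|\Ca|\le\Ca_0$ and $0<\lambda\le1/16$, problem \eqref{main} has at most one solution with $\bn\in\cG(\delta,A)$, up to an additive constant in the pressure. For such a solution $|\kappa|\le\cos(\delta/2)$, and we have:

(i) the apparent angle satisfies
\begin{equation}\label{law}
\big|g(\app)-g(\theta_0)-\Ca\ln(1/\lambda)\big|\le C|\Ca|;
\end{equation}

(ii) for $0<y\le1$,
$$\big|g(\theta(y))-g(\theta_0)-\Ca\ln(1+y/\lambda)\big|\le C(|\Ca|+y),\qquad |X(y)-X_{\rm cap}(y)|\le C|\Ca| .$$
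\end{theorem}

\begin{theorem}\label{thm2}
There is $\Ca_1=\Ca_1(d,M,\alpha,\delta)>0$ with the following property. Let $0<|\Ca|\le\Ca_1$, $0<\lambda\le1/16$ and $2\delta\le\theta_0\le\pi-2\delta$, and suppose that
\begin{equation}\label{range}
g(2\delta)\le g(\theta_0)+\Ca\ln(1/\lambda)\le g(\pi-2\delta).
\end{equation}
Then \eqref{main} has a solution with $\bn\in\cG(\delta,4)$.
\end{theorem}

\begin{remark}
Fix $\theta_0\in(0,\pi)$, and let $\Ca\to0$ with $\Ca\ln(1/\lambda)\to\tau\in[-\infty,\infty]$. By the two theorems, there are solutions staying in some fixed class $\cG(\delta,A)$ if and only if
$$-g(\theta_0)<\tau<g(\pi)-g(\theta_0).$$
Here $g(\pi)$ is finite exactly when $M>0$. The finite endpoints are the maximal speeds of dewetting and wetting predicted in \cite{Cox}.
\end{remark}

Let us outline the proof. As is customary for steady free boundary problems \cite{Sol}, we first prescribe $\Gamma$ and solve the \emph{reduced problem}. This is \eqref{main} without the condition on $\theta(0+)$ and without the normal component of the stress balance. It does not involve $\Ca$. Let
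\begin{equation}\label{defN}
N[\bn]:=\nu\cdot\jump{\sigma[\bu,p]}\nu-\big(\nu\cdot\jump{\sigma[\bu,p]}\nu\big)\big|_{z=0}.
\end{equation}
The remaining equation is $\nabla_z\cdot\bn=\Ca\,N[\bn]+\mathrm{const}$.

The first auxiliary function is the wedge flow of \cite{HS}, with its opening angle replaced by the local angle of the chord from $L$ to $\Gamma$. This is the slowly varying wedge of the formal theories \cite{V,Cox,Sn}. For a solution of \eqref{main}, it leads to
$$N=\frac{f(\theta)\sin\theta}{y}\Big(1+O\big(|\Ca|+(\lambda/y)^\beta+y^\beta\big)\Big),\qquad\lambda\le y\le1,$$
with some $\beta>0$. Each further auxiliary function gains one power of $\Ca$. Any $\beta>0$ makes the last two errors integrable with respect to $dy/y$, so we need no spectral information about the corner. Moreover, a point of $\Gamma$ is about as far from the wall as it is from $L$. Hence the slip condition enters the uniform estimates only through the energy. Finally, $N$ is Lipschitz continuous in $\bn$, uniformly in $\lambda$, in a norm with weight $y^{-\beta}$. This gives uniqueness, and existence follows by continuation in $\Ca$.

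\subsection{Higher-order corrections}
The whole sequence of auxiliary functions shows that, at intermediate scales, the bending of the interface is determined by its local inclination to every order in $\Ca$.

\begin{theorem}\label{thm3}
There are $\beta=\beta(d,M,\delta)>0$ and smooth functions $f_1=f,f_2,f_3,\dots$ on $[\delta/2,\pi-\delta/2]$, independent of $d$, $\lambda$, $\Ca$ and $\theta_0$, such that every solution in Theorem \ref{thm1} satisfies, for $n\ge1$ and $\lambda\le y\le1/2$,
$$\Big|y\theta'(y)-\sum_{k=1}^n\Ca^kf_k(\theta(y))\Big|\le C|\Ca|\Big(|\Ca|^n+(\lambda/y)^\beta+y^\beta\Big)+Cy .$$
\end{theorem}

The case $n=2$ allows us to identify the error in \eqref{law}. As predicted in \cite{HR,Cox}, it splits into a microscopic and a macroscopic part.

\begin{theorem}\label{thm4}
There are functions $Q_{\rm in}$ and $Q_{\rm out}$ on $(2\delta,\pi-2\delta)$, the first independent of $d$, with the following property. Let $\theta_0,\theta_1\in(2\delta,\pi-2\delta)$, and let $\Ca\to0$ and $\lambda\to0$ in such a way that $\Ca\ln(1/\lambda)\to g(\theta_1)-g(\theta_0)$. Then the solutions of Theorem \ref{thm2} satisfy
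$$g(\app)=g(\theta_0)+\Ca\big(\ln(1/\lambda)+Q_{\rm in}(\theta_0)+Q_{\rm out}(\theta_1)+o(1)\big).$$
\end{theorem}

\begin{remark}
The functions $Q_{\rm in}$ and $Q_{\rm out}$ are given in \eqref{Q} in terms of two linear problems that contain no small parameter. Our constants are not uniform as $\delta\to0$, so complete wetting ($\theta_0=0$) is not covered. We make no claim about nonsymmetric solutions or about interfaces outside the classes $\cG$.
\end{remark}

The paper is organized as follows. Section \ref{sec2} contains a weighted estimate for the Stokes equations near the contact line, proved in the Appendix, and the solution of the wedge problem. In Section \ref{sec3} we construct the auxiliary functions and estimate $N[\bn]$. In Section \ref{sec4} we feed these estimates into the equation for the interface and argue by induction. The four theorems are proved in Section \ref{sec5}.

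\section{Preliminary results}\label{sec2}

Let $x=r\cos\phi$, $y=r\sin\phi$ be polar coordinates in the meridian plane, and let $\bar r=\min(r,1)$. We write $\nabla^\perp=(\partial_y,-\partial_x)$, and we say that $\bw$ has \emph{stream function} $\psi$ if $(w_x,w_y)=\rho^{-m}\nabla^\perp\psi$. Such a field is divergence free.

\subsection{Estimates for Stokes equations near the contact line}
Let $\bn\in\cG$. Denote by $V$ the space of symmetric divergence-free fields in $H^1(\Omega)$ which are tangent to $\Sigma$ and to $\Gamma$. We look for $\bw\in V$ such that, for all $\bphi\in V$,
\begin{equation}\label{weak}
a(\bw,\bphi):=\int_\Omega2\mu\,e(\bw):e(\bphi)+\frac1\lambda\int_\Sigma\mu\,\bw\cdot\bphi=\int_\Omega{\bf f}\cdot\bphi+\int_\Gamma{\bf b}\cdot\bphi+\int_\Sigma{\bf h}\cdot\bphi .
\end{equation}
For $i\ge1$, let $Z_i$ be the part of $\Omega$ where $2^{-i-1}<|x-X(y)|+y<2^{-i}$. Let $Z_0$ be the part where $|x-X(y)|+y>1/2$. Then $\bar r$ is comparable to $2^{-i}$ on $Z_i$. The local energies are
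$$\cD_i(\bw):=\int_{Z_i}\Big(|\nabla\bw|^2+\frac{|\bw|^2}{\bar r^2}\Big)+\frac1\lambda\int_{\Sigma\cap\partial Z_i}|\bw|^2 .$$
A positive function $E$ on $(0,1]$ is called a \emph{$\beta$-gauge} if
$$E(s)\le E(y)\max(s/y,y/s)^\beta\quad\text{for all }s,y,\qquad\int_0^1E(y)^2\,\frac{dy}y<\infty .$$

\begin{prop}\label{key}
There is $\beta=\beta(d,M,\delta)\in(0,1/2]$ with the following property. Let $\bn\in\cG$ and let $E$ be a $\beta$-gauge. Let ${\bf f},{\bf b},{\bf h}$ be symmetric fields which vanish for $|x|\ge x_0$ and satisfy everywhere
\begin{equation}\label{data}
\|{\bf f}\|_{0,P}\le\frac{E(\bar r)}{\bar r^2},\qquad\|{\bf b}\|_{1,y}\le\frac{E(y)}y,\qquad|{\bf h}|\le\frac{E(\bar r)}{\sqrt{\bar r\min(\bar r,\lambda)}} .
\end{equation}
Then \eqref{weak} has a unique solution $\bw\in V$, and
\begin{equation}\label{energy}
\cD_i(\bw)\le CE(2^{-i})^2,\qquad i\ge0 .
\end{equation}
If $q$ is the associated pressure, then for every $K>0$,
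\begin{equation}\label{pointwise}
\|\bw\|_{2,P}+y^2\|\nabla q\|_{0,P}\le C_KE(y)\qquad\text{at all points $P$ with }|x|\le Ky .
\end{equation}
The normal stress $N_\bw$, formed from $(\bw,q)$ as in \eqref{defN}, satisfies
\begin{equation}\label{Nw}
\|N_\bw\|_{1,y}\le CE(y)/y,\qquad0<y\le1 .
\end{equation}
The constants may also depend on $x_0$.
\end{prop}

From now on $\beta$ is this exponent. In all applications $x_0$ depends only on $\delta$. The next lemma justifies the integrations by parts below.

\begin{lemma}\label{dense}
The fields in $V$ which have bounded support and vanish near $L$ are dense in $V$.
\end{lemma}

Both statements are proved in the Appendix. The difference $\bw$ of two solutions of the reduced problem lies in $V$, and $a(\bw,\bphi)=0$ for the fields $\bphi$ of Lemma \ref{dense}. Hence $\bw=0$. The reduced problem thus has at most one solution, up to one pressure constant in each fluid, and these constants do not affect \eqref{defN}.

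\subsection{Flow in a straight wedge}
In this subsection all fields are planar. The first fluid fills the sector $0<\phi<\vartheta$ and the second fills $\vartheta<\phi<\pi$.

\begin{lemma}\label{wedge}
Let $0<\vartheta<\pi$ and $s,\tau\in\mathbb R$. For $j=1,2$, let ${\bf f}_j$ be homogeneous of degree $-2$ and smooth for $0\le\phi\le\pi$. There are unique functions $F_j(\phi)$ and $P_j(\phi)$ such that ${\bf V}=\nabla^\perp(rF_j)$ and $\Pi=P_j/r$ satisfy $-\mu\Delta{\bf V}+\nabla\Pi={\bf f}_j$ in the $j$th sector, $F_j=0$ on the two rays bounding it, and
$${\bf V}=s\,{\bf e}_x\ \text{ on the wall},\qquad\jump{{\bf V}}=0,\quad\jump{\sigma_{r\phi}}=\tau/r\ \text{ on }\{\phi=\vartheta\}.$$
They extend smoothly to $[0,\pi]$ and depend smoothly on $\vartheta$ and on the data. If ${\bf f}_j=0$, $\tau=0$ and $s=1$, then $\jump{\sigma_{\phi\phi}}=f(\vartheta)/r$.
\end{lemma}

\begin{proof}
A curl-free field ${\bf A}$ which is homogeneous of degree $-2$ is the gradient of $-(x,y)\cdot{\bf A}$. Hence the momentum equation is equivalent to its curl, which prescribes $(\partial_\phi^2+1)^2F_j$. Since $V_r=F_j'$ and $V_\phi=-F_j$, we have a linear boundary value problem for fourth-order equations, with eight conditions, or four if $M=0$. It suffices to prove uniqueness.

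Let ${\bf f}_j=0$. Then $F_j$ is a combination of $\sin\phi$, $\cos\phi$, $\phi\sin\phi$ and $\phi\cos\phi$. With $G_j=F_j''+F_j$, we have $\sigma_{r\phi}=\mu G_j/r$ and $\sigma_{\phi\phi}=-\Pi=\mu G_j'/r$. Let $W$ be the radial velocity on $\{\phi=\vartheta\}$. Write $S=\sin\vartheta$ and $T=\cos\vartheta$, and use the notation of \eqref{coxf}. As $\Delta_j>0$, the values of $F_j$ and $F_j'$ on the two rays determine $F_j$. At $\phi=\vartheta$ one finds
\begin{align*}
G_1&=\frac2{\Delta_1}\big[s(S-\vartheta T)+W(\vartheta-ST)\big],&G_1'&=\frac{2S}{\Delta_1}(WS+s\vartheta),\\
G_2&=\frac2{\Delta_2}\big[s(S+\bar\vartheta T)-W(\bar\vartheta+ST)\big],&G_2'&=\frac{2S}{\Delta_2}(WS-s\bar\vartheta).
\end{align*}
The coefficient of $W$ in $G_1-MG_2$ is positive. So the condition $G_1-MG_2=\tau$ determines $W$, which proves uniqueness. For $\tau=0$ and $s=1$,
$$W=\frac{M\Delta_1(S+\bar\vartheta T)-\Delta_2(S-\vartheta T)}{\Delta_2(\vartheta-ST)+M\Delta_1(\bar\vartheta+ST)},$$
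and substitution gives $G_1'-MG_2'=f(\vartheta)$, in agreement with \cite{HS,Cox}.
\end{proof}

\section{Estimates for the normal stress}\label{sec3}

We measure the local opening of the wedge by the slope of the chord,
$$t(y):=X(y)/y .$$
A dot denotes $y\,d/dy$. For $\bn\in\cG$ we have
\begin{equation}\label{chord}
\cot\theta=t+\dot t,\qquad|t|\le\cot\delta,\qquad\|t\|_{3,y}\le C\quad\text{for }y\le1/2 .
\end{equation}
Fix a function $R(x,y)\ge y$ on $\{y\ge0\}$ which is smooth and positive away from the origin, homogeneous of degree one, and equal to $y$ for $\delta/2\le\phi\le\pi-\delta/2$. Then $R$ is comparable to $r$, and $R=y$ on $\Gamma$. Put
$$J=[-\cot(\delta/2),\cot(\delta/2)],\qquad\vartheta(t)=\operatorname{arccot}t\in(0,\pi).$$
In the coordinates $(R,\phi)$, the interface is the graph $\phi=\vartheta(t(R))$.

\subsection{Construction of the auxiliary functions}
For the moment we regard $t\in J$ as an independent variable, and we consider formal power series
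$$\Psi=\sum_{k\ge0}\Ca^krF_j^k(\phi,t),\quad\Pi=\sum_{k\ge0}\Ca^k\frac{P_j^k(\phi,t)}r,\quad\mathcal N=\sum_{k\ge0}\Ca^kN_k(t),\quad B=\sum_{k\ge1}\Ca^kB_k(t).$$
The series $B$ stands for $\dot t$. Accordingly, planar derivatives and the normal are formed by the rules
\begin{equation}\label{rule}
\nabla\ \longrightarrow\ \nabla+B\,\frac{\nabla R}R\,\partial_t,\qquad\nu=\frac{(-1,\,t+B)}{\sqrt{1+(t+B)^2}} .
\end{equation}

\begin{lemma}\label{formal}
There are smooth coefficients, depending only on $M$ and $R$, such that the following holds. Each $F_j^k$ vanishes on the wall and at $\phi=\vartheta(t)$, where also $\jump{\partial_\phi F^k}=0$. On the wall, $\partial_y(rF^k_j)$ equals $1$ for $k=0$ and $0$ for $k\ge1$. With ${\bf V}=\nabla^\perp\Psi$, we have as formal series
\begin{gather}
\mu\Delta{\bf V}=\nabla\Pi,\qquad\jump{\sigma[{\bf V},\Pi]}\nu=y^{-1}\mathcal N\nu\quad\text{at }\phi=\vartheta(t),\label{formal1}\\
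B+BB'+\Ca\big(1+(t+B)^2\big)^{3/2}\mathcal N=0.\label{formal2}
\end{gather}
Moreover, $N_0=f(\vartheta)\sin\vartheta$.
\end{lemma}

\begin{proof}
For $k=0$ we use Lemma \ref{wedge} with ${\bf f}_j=0$, $\tau=0$ and $s=1$. Since $y=r\sin\vartheta$ on the ray, $N_0=f(\vartheta)\sin\vartheta$.

Suppose that all coefficients of order less than $k$ are known. The coefficient of $\Ca^k$ in \eqref{formal2} is $B_k$ plus known terms, and this defines $B_k$. Now take the coefficient of $\Ca^k$ in the momentum equation and in the tangential part of the stress condition. The derivatives \eqref{rule} lower the degree of homogeneity in $(x,y)$ by one. For each fixed $t$ we therefore obtain the problem of Lemma \ref{wedge} for $(F_j^k,P_j^k)$, with $s=0$. Its data ${\bf f}_j$ and $\tau$ are determined by $B_1,\dots,B_k$ and by the profiles of order less than $k$, and they are smooth in $t$. We solve this problem. The normal part of the stress condition then defines $N_k$.
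\end{proof}

A superscript $(n)$ denotes truncation after the power $\Ca^n$. In particular $B^{(0)}=0$.

\subsection{Estimates for a prescribed interface}
For $n\ge0$ and $|\Ca|\le1$, define the $\beta$-gauge
$$E_n(y):=\min(y/\lambda,\lambda/y)^\beta+y^\beta+|\Ca|^n\min(y/\lambda,1)^\beta .$$
Fix a smooth function $\chi$ with $\chi=0$ on $(-\infty,1]$ and $\chi=1$ on $[2,\infty)$, and put
$$\zeta(s)=\chi(s/\lambda)\big(1-\chi(4s)\big),\qquad\chi_*(x,z)=\chi\Big(\frac{|x|}{\Lambda(1-\rho^2)}\Big),\qquad\Lambda=1+\cot\delta .$$
Thus $\zeta$ is supported in $[\lambda,1/2]$ and equals $1$ on $[2\lambda,1/4]$. The function $\chi_*$ vanishes near $\Gamma\setminus L$ and equals $1$ for $|x|\ge4\Lambda y$.

\begin{prop}\label{stress}
Let $\bn\in\cG$, $n\ge0$ and $|\Ca|\le1$. Suppose that
\begin{equation}\label{Hn}
\big\|\dot t-B^{(n)}(t)\big\|_{2,y}\le C_0E_n(y)\qquad\text{for }\lambda\le y\le1/2 .
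\end{equation}
Then the reduced problem has a solution, and
\begin{equation}\label{Nexp}
\big\|N[\bn]-y^{-1}\zeta\,\mathcal N^{(n)}(t)\big\|_{1,y}\le CE_n(y)/y\qquad\text{for }0<y\le1,
\end{equation}
where $C$ depends also on $C_0$.
\end{prop}

\begin{proof}
{\bf Step I. Construction of $\bv$ and $\bar p$.}
Let $\psi_\infty(y)=\int_0^y\rho^mU_\infty$. Let $\bv$ be the field with stream function
\begin{equation}\label{aux}
\psi=\zeta(R)\,\Psi^{(n)}\big|_{t=t(R)}+\chi(4R)\,\chi_*\,\psi_\infty,\qquad\text{and let}\quad\bar p=\zeta(R)\,\Pi^{(n)}\big|_{t=t(R)}+p_\infty .
\end{equation}
As $\bu_\infty$ has zero flux, $\psi_\infty$ is $\rho^{m+1}$ times a polynomial in $\rho^2$. Hence $\bv$ is smooth near the axis. For $|x|\ge x_0(\delta)$ we have $(\bv,\bar p)=(\bu_\infty,p_\infty)$, and $\bv=0$ for $R\le\lambda$.

The function $\psi$ vanishes on $\Sigma$ and on both sides of $\Gamma$, so $\bv$ is tangent to both. By Lemma \ref{formal}, the derivative of $\psi$ in $\phi$ at fixed $R$ is continuous across $\Gamma$. This direction is transversal to $\Gamma$, so $\jump{\bv}=0$. On the wall $U_\infty=1+O(\lambda)$, and therefore
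\begin{equation}\label{wallv}
|v_x-1|\le C\lambda\qquad\text{on }\Sigma\cap\{R\ge2\lambda\}.
\end{equation}
By \eqref{chord}, in each fluid
\begin{equation}\label{crudev}
|\bv|+\bar r|\nabla\bv|+\bar r^2|\nabla^2\bv|+\bar r|\bar p-p_\infty|+\bar r^2|\nabla\bar p|\le C,
\end{equation}
with the corresponding H\"older bounds for $\nabla^2\bv$ and $\nabla\bar p$ at the scale $\bar r$.

The field $\bv+\bw$ is a weak solution of the reduced problem if $\bw$ solves \eqref{weak} with
\begin{equation}\label{resid}
{\bf f}=\mu\Delta\bv-\nabla\bar p,\qquad{\bf b}=-\big(\jump{\sigma[\bv,\bar p]}\nu\big)_{\rm tan},\qquad{\bf h}=\mu\Big(\partial_yv_x+\frac{1-v_x}\lambda\Big){\bf e}_x .
\end{equation}
These data vanish for $|x|\ge x_0$.

{\bf Step II. Estimates of ${\bf f}$, ${\bf b}$ and ${\bf h}$.}
We claim that
\begin{equation}\label{claim}
\|{\bf f}\|_{0,P}\le\frac{CE_n(\bar r)}{\bar r^2},\qquad\big\|\jump{\sigma[\bv,\bar p]}\nu-y^{-1}\zeta\,\mathcal N^{(n)}(t)\,\nu\big\|_{1,y}\le\frac{CE_n(y)}y .
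\end{equation}
If the ball in question meets $\{\lambda\le R\le2\lambda\}$ or $\{R\ge1/4\}$, then $E_n\ge1/C$ on it, and \eqref{claim} follows from \eqref{crudev}. In $\{R<\lambda\}$ only $p_\infty$ contributes. Its contribution is bounded, and $E_n(y)\ge y^\beta$.

It remains to consider balls in $\{2\lambda<R<1/4\}$, where no cut-off is present. Put $\eta=\dot t-B^{(n)}(t)$. For any function $G(x,y,t)$, the chain rule gives
$$\nabla\big[G(x,y,t(R))\big]=\Big(\nabla G+B^{(n)}\frac{\nabla R}R\,\partial_tG\Big)+\eta(R)\,\frac{\nabla R}R\,\partial_tG .$$
Also $\cot\theta=t+B^{(n)}(t)+\eta$. So the true derivatives and the true normal differ from \eqref{rule}, with $B$ truncated, only by terms containing $\eta$. Hence ${\bf f}$ is a finite sum of terms homogeneous of degree $-2$, with smooth bounded coefficients depending on $t$ and $y$. Each term carries one of the following factors:
\begin{itemize}
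\item a factor $\Ca^{n+1}$, because the lower powers cancel by \eqref{formal1};
\item a factor $\eta$, $\dot\eta$ or $\ddot\eta$, evaluated at $R$;
\item if $d=3$, a factor $O(R)$, which comes from $\rho^{-1}-1$, from a derivative of $\rho^{-1}$, or from the lower-order terms of the axisymmetric Laplacian.
\end{itemize}
By \eqref{Hn}, each factor is $O(E_n)$ in the scaled $C^\alpha$ norm. The error in the stress has the same structure with degree $-1$. It involves only two derivatives of $\psi$, so $\ddot\eta$ does not occur, and each factor is $O(E_n)$ in the scaled $C^{1,\alpha}$ norm. This proves \eqref{claim}.

By \eqref{wallv} and \eqref{crudev}, $|{\bf h}|\le C/(\lambda+\bar r)$. Since $\beta\le1/2$,
$$\sqrt{\bar r\min(\bar r,\lambda)}\;|{\bf h}|\le C\min\big(\bar r/\lambda,(\lambda/\bar r)^{1/2}\big)\le CE_n(\bar r).$$

{\bf Step III. Estimates of $\bu$ and $N[\bn]$.}
By Step II, Proposition \ref{key} applies with $E=CE_n$. The pair $(\bu,p)=(\bv+\bw,\bar p+q)$ solves the reduced problem. It is classical away from $L$ by Lemma \ref{local}. Estimate \eqref{Nexp} follows from \eqref{claim} and \eqref{Nw}. The constant subtracted in \eqref{defN} from the normal stress of $(\bv,\bar p)$ is bounded, and it is harmless because $E_n(y)/y\ge1$.
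\end{proof}

By \eqref{chord}, condition \eqref{Hn} holds with $n=0$ for every $\bn\in\cG$. So $N[\bn]$ is defined on all of $\cG$. Moreover $E_0\le3\min(y/\lambda,1)^\beta$. From \eqref{Nexp}, \eqref{crudev} and \eqref{pointwise} we get
\begin{align}
y\,\|N[\bn]\|_{1,y}&\le C\min(y/\lambda,1)^\beta,\label{crudeN}\\
\|\bu\|_{2,P}+y^2\|\nabla p\|_{0,P}&\le C_K\min(y/\lambda,1)^\beta\qquad\text{for }|x|\le Ky.\label{crudeu}
\end{align}

\subsection{Dependence on the interface}
We use the norm
$$\|\bn\|_*:=\sup_{0<y\le1}y^{-\beta}\|\bn\|_{2,y}.$$

\begin{prop}\label{lip}
For $\bn,\tilde\bn\in\cG$ and $0<y\le1$,
$$\|N[\bn]-N[\tilde\bn]\|_{1,y}\le Cy^{\beta-1}\|\bn-\tilde\bn\|_* .$$
\end{prop}

\begin{proof}
Let $\epsilon=\|\bn-\tilde\bn\|_*$ be finite and positive. Since $\cG$ is convex, we may subdivide the segment between $\bn$ and $\tilde\bn$ and assume that $\epsilon$ is small. We have $\nabla_zX=-\bn/\sqrt{1-|\bn|^2}$, and $X=\tilde X=0$ on the wall. Hence $\|X-\tilde X\|_{3,y}\le C\epsilon y^{1+\beta}$. The map
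$$\Phi(x,z)=\big(x+(1-\chi_*)(X-\tilde X),\,z\big)$$
is the identity for $|x|\ge4\Lambda y$, and $\|\nabla\Phi-\mathbb I\|_{2,P}\le C\epsilon y^\beta$. It is thus a diffeomorphism of $\mathbb R\times D$, and it takes $\tilde\Gamma$ to $\Gamma$.

Let $(\tilde\bu,\tilde p)$ solve the reduced problem for $\tilde\Gamma$. As auxiliary functions for $\Gamma$ we now take its Piola transform,
$$\bv=\Big(\frac{(\nabla\Phi)\tilde\bu}{\det\nabla\Phi}\Big)\circ\Phi^{-1},\qquad\bar p=\tilde p\circ\Phi^{-1}.$$
The field $\bv$ is symmetric, divergence free, continuous across $\Gamma$ and tangent to it. It equals $\tilde\bu$ for $|x|\ge4\Lambda y$. By \eqref{crudeu}, $\bv-\bu_\infty\in H^1(\Omega)$, so $\bw=\bu-\bv\in V$.

In \eqref{resid} we now have ${\bf h}=0$, and ${\bf f}$ is supported in $\{|x|\le4\Lambda y\}$. Since $(\tilde\bu,\tilde p)$ is an exact solution, every term of ${\bf f}$ and ${\bf b}$ contains $\nabla\Phi-\mathbb I$, a derivative of it, or $\nu-\tilde\nu$. The same is true of the difference between the normal stresses of $(\bv,\bar p)$ and $(\tilde\bu,\tilde p)$ at the same $z$, in which the pressures cancel. Let $N_\bv$ be formed from $(\bv,\bar p)$ as in \eqref{defN}. Then \eqref{crudeu} gives
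$$y^2\|{\bf f}\|_{0,P}+y\|{\bf b}\|_{1,y}+y\|N_\bv-N[\tilde\bn]\|_{1,y}\le C\epsilon y^\beta .$$
By Lemma \ref{dense}, $\bw$ solves \eqref{weak}. The result follows from \eqref{Nw} with $E=C\epsilon y^\beta$.
\end{proof}

\section{Estimates for the interface}\label{sec4}

\subsection{Reduction to a fixed point equation}
Let $N$ be a radial integrable function on $D$ with mean value $\bar N$, and put
$$\mathcal IN:=-\frac z{|z|}\,\rho^{-m}\int_0^y(1-s)^m\big(N(s)-\bar N\big)\,ds .$$
This is the symmetric field with divergence $N-\bar N$, and it vanishes on $\partial D$. It satisfies
\begin{equation}\label{I}
\|\mathcal IN\|_*\le C\sup_{0<y\le1}y^{1-\beta}\|N\|_{1,y}.
\end{equation}
Away from the axis this is read off from the formula. Near the axis it is the interior Schauder estimate, since $\mathcal IN$ is the gradient of a solution of $\Delta_zG=N-\bar N$.

A symmetric $C^1$ field with constant divergence is a multiple of $z$, and the pressure in $\Omega_1$ may be changed by a constant. Hence $\bn\in\cG$ gives a solution of \eqref{main} if and only if
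\begin{equation}\label{fix}
\bn=\mathcal T_{\Ca}(\bn):=z\cos\theta_0+\Ca\,\mathcal IN[\bn].
\end{equation}
By \eqref{I}, \eqref{crudeN} and Proposition \ref{lip}, for $\bn,\tilde\bn\in\cG$,
\begin{equation}\label{T}
\|\mathcal IN[\bn]\|_*\le C\lambda^{-\beta},\qquad\|\mathcal T_{\Ca}(\bn)-\mathcal T_{\Ca}(\tilde\bn)\|_*\le C|\Ca|\,\|\bn-\tilde\bn\|_* .
\end{equation}

In the rest of this section, $\bn\in\cG$ solves \eqref{fix} with $0<|\Ca|\le1$, and $N=N[\bn]$. Then $\nabla_z\cdot\bn=(d-1)\kappa+\Ca\,N$, where $|\kappa|\le C$ by the definition of $\cG$. Integrating from the axis, we find
\begin{equation}\label{cos}
\cos\theta(y)=\kappa\rho+\Ca\,\rho^{-m}\int_y^1(1-s)^mN(s)\,ds .
\end{equation}
By \eqref{crudeN} and the argument used for \eqref{I},
\begin{equation}\label{cap}
|\bn-\kappa z|\le C|\Ca|\ln(2/y),\qquad y\,\|\nabla(\bn-\kappa z)\|_{1,y}\le C|\Ca| .
\end{equation}

\subsection{Higher-order estimates}

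\begin{prop}\label{induct}
Condition \eqref{Hn} holds for every $n\ge0$, with $C_0\le C$. Moreover, there are smooth functions $f_1=f,f_2,\dots$ on $[\delta/2,\pi-\delta/2]$, determined by the coefficients of Lemma \ref{formal}, such that for $n\ge1$ and $0<y\le1$,
\begin{equation}\label{Ntheta}
\Big|\frac{yN(y)}{\sin\theta(y)}-\mathbf 1_{\{y\ge\lambda\}}\sum_{k=1}^n\Ca^{k-1}f_k(\theta(y))\Big|\le CE_n(y).
\end{equation}
\end{prop}

\begin{proof}
Let $\lambda\le y\le1/2$. In Step I, the symbol $O(\cdot)$ refers to the norm $\|\cdot\|_{1,y}$.

{\bf Step I. Induction on $n$.}
Since $H=\theta'\sin\theta+m\rho^{-1}\cos\theta$, the equation for the interface gives
\begin{equation}\label{thetaeq}
\dot\theta\sin\theta=\Ca\,yN+O(y).
\end{equation}
By \eqref{chord}, this can be written as
\begin{equation}\label{teq}
\ddot t+\dot t=-\Ca\big(1+(t+\dot t)^2\big)^{3/2}yN+O(y).
\end{equation}
We know \eqref{Hn} for $n=0$. Assume it for some $n$, and let $\eta=\dot t-B^{(n)}(t)$. By Proposition \ref{stress},
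\begin{equation}\label{yN}
yN=\mathcal N^{(n)}(t)+O(E_n).
\end{equation}
Here we dropped $\zeta$, because $E_n\ge1/C$ wherever $\zeta\ne1$ in the present range. We insert \eqref{yN} and $\dot t=B^{(n)}(t)+\eta$ into \eqref{teq}. The terms without $\eta$ cancel up to $O(|\Ca|^{n+1})$, by \eqref{formal2}. Apart from $\dot\eta+\eta$, every term containing $\eta$ has a factor $\Ca$. Thus
\begin{equation}\label{etaeq}
(y\eta)'=\dot\eta+\eta=O\big(|\Ca|^{n+1}+|\Ca|E_n+y\big)=O(E_{n+1}).
\end{equation}
By the definition of the norms, this holds pointwise on $(\lambda/2,3/4)$. As $\eta$ is bounded and $E_{n+1}$ is a $\beta$-gauge, on this interval
$$|\eta(y)|\le\frac{C\lambda}y+\frac Cy\int_{\lambda/2}^yE_{n+1}(s)\,ds\le CE_{n+1}(y).$$
Using \eqref{etaeq} again to bound the derivatives of $\eta$, we get $\|\eta\|_{2,y}\le CE_{n+1}(y)$. The term $\Ca^{n+1}B_{n+1}(t)$ obeys the same bound. So \eqref{Hn} holds for $n+1$.

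{\bf Step II. Expansion in terms of $\theta$.}
By Step I, $\cot\theta=t+B^{(n)}(t)+O(E_n)$ pointwise. Since $B$ has no constant term, the formal series $t+B(t)$ has a formal inverse with smooth coefficients on $J$. By Taylor's formula, $t$ agrees up to $O(E_n)$ with the truncated inverse evaluated at $\cot\theta$. We substitute this into \eqref{yN}, divide by $\sin\theta$, and expand in $\Ca$. The coefficients define the functions $f_k$, and $f_1=N_0(\cot\theta)/\sin\theta=f$. This proves \eqref{Ntheta} for $\lambda\le y\le1/2$. For $y<\lambda$ and for $y>1/2$, it follows from \eqref{crudeN}.
\end{proof}

\section{Proofs of the main theorems}\label{sec5}

\subsection{Uniqueness and the Cox--Voinov law}

\begin{proof}[Proof of Theorem \ref{thm1}]
Let $\bn,\tilde\bn\in\cG$ solve \eqref{fix}. By the first inequality in \eqref{T}, $\|\bn-\tilde\bn\|_*$ is finite. By the second, it is zero if $C|\Ca|<1$. This proves uniqueness.

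Given a solution, define
$$\xi(y):=\kappa+\Ca\int_y^1(1-s)^mN(s)\,ds .$$
Then $\xi(1)=\kappa$, and $\xi(0)=\cos\theta_0$ by \eqref{cos}. From \eqref{cos} and \eqref{crudeN} we also obtain
\begin{equation}\label{xi}
|\cos\theta-\rho\,\xi|=(\rho^{-m}-\rho)\,|\xi-\kappa|\le C|\Ca|\,y\ln(2/y),\qquad|\xi'|\le C|\Ca|/y .
\end{equation}
For $y\le|\Ca|$, the first bound gives $|\xi|\le\cos\delta+C|\Ca|$. By the second, $\xi$ changes by at most $C|\Ca|\ln(1/|\Ca|)$ on $[|\Ca|,1]$. If $\Ca_0$ is small, we may therefore write
$$\xi=\cos\Theta,\qquad\delta/2\le\Theta\le\pi-\delta/2,\qquad\Theta(0)=\theta_0,\quad\Theta(1)=\app .$$
In particular $|\kappa|\le\cos(\delta/2)$. By \eqref{xi},
\begin{equation}\label{thth}
|\theta-\Theta|\le C\min\big(y^{1/2},\,y+|\Ca|\big).
\end{equation}
The definition of $g$ gives
\begin{equation}\label{dg}
y\frac d{dy}g(\Theta)=\Ca\,\mathcal W(y),\qquad\mathcal W:=\frac{y\rho^mN}{f(\Theta)\sin\Theta}.
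\end{equation}
By \eqref{Ntheta} with $n=1$ and \eqref{thth},
\begin{equation}\label{W1}
\big|\mathcal W-\mathbf 1_{\{y\ge\lambda\}}\big|\le CE_1,\qquad\int_0^1E_1\,\frac{dy}y\le C\big(1+|\Ca|\ln(1/\lambda)\big).
\end{equation}
We integrate \eqref{dg} over $(0,1)$ with respect to $dy/y$. Since $g(\Theta)$ is bounded,
$$|\Ca|\ln(1/\lambda)\le C+C|\Ca|^2\ln(1/\lambda).$$
For small $\Ca_0$ it follows that $|\Ca|\ln(1/\lambda)\le C$. So the integral in \eqref{W1} is bounded, and integration over $(0,y)$ yields
\begin{equation}\label{Theta}
\big|g(\Theta(y))-g(\theta_0)-\Ca\ln(1+y/\lambda)\big|\le C|\Ca|,\qquad0\le y\le1 .
\end{equation}
The case $y=1$ gives (i). The first estimate in (ii) follows from \eqref{Theta} and \eqref{thth}. By \eqref{cap}, $|X'-X_{\rm cap}'|\le C|\Ca|\ln(2/y)$, and integration gives the second.
\end{proof}

\subsection{Existence}

\begin{proof}[Proof of Theorem \ref{thm2}]
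We work in $\cG=\cG(\delta,4)$. Let $c$ lie between $0$ and $\Ca$, and suppose that $\bn\in\cG$ is a fixed point of $\mathcal T_c$. If $c=0$, then $\bn=z\cos\theta_0$. Otherwise the preceding estimates hold with $c$ in place of $\Ca$. By \eqref{range} and \eqref{Theta}, $\Theta$ takes its values within $C|\Ca|$ of $[2\delta,\pi-2\delta]$. In either case, by \eqref{xi} and \eqref{cap},
$$|\bn|\le\cos2\delta+C|\Ca|,\qquad\|\bn\|_{2,y}\le1+\sqrt2+C|\Ca| .$$
Let $\epsilon=(\cos\delta-\cos2\delta)/2$. If $\Ca_1$ is small, the complete metric space
$$\mathcal K=\{\tilde\bn\text{ symmetric}:\|\tilde\bn-\bn\|_*\le\epsilon\}$$
is therefore contained in $\cG$. By \eqref{T}, for $|c'|\le\Ca_1$ the map $\mathcal T_{c'}$ has Lipschitz constant at most $1/2$ on $\mathcal K$, and
$$\|\mathcal T_{c'}(\bn)-\bn\|_*=|c'-c|\,\|\mathcal IN[\bn]\|_*\le C\lambda^{-\beta}|c'-c| .$$
If $|c'-c|\le\epsilon\lambda^\beta/(2C)$, then $\mathcal T_{c'}$ maps $\mathcal K$ into itself and has a fixed point there. This step size does not depend on $c$. Starting from $c=0$, we reach $c=\Ca$ in finitely many steps.
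\end{proof}

\subsection{Higher-order corrections}

\begin{proof}[Proof of Theorem \ref{thm3}]
Insert \eqref{Ntheta} into \eqref{thetaeq}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm4}]
By \eqref{Theta}, $\Theta(y)\to\theta_1$ locally uniformly in $y\in(0,1]$, and $\Theta(\lambda Y)\to\theta_0$ locally uniformly in $Y\in(0,\infty)$. Write $\bu=\bv+\bw$ as in Proposition \ref{stress} with $n=1$. By \eqref{energy},
\begin{equation}\label{wE1}
\cD_i(\bw)\le CE_1(2^{-i})^2 .
\end{equation}

{\bf Step I. The outer limit.}
By \eqref{cap}, away from $L$ the interface converges in $C^3$ to the spherical cap with contact angle $\theta_1$. The field $\bv$ converges away from $L$ to a field $\bv_*$. It is given by \eqref{aux} for this cap with $\Ca=\lambda=0$ and $\chi(R/\lambda)$ replaced by $1$, so it depends only on $\theta_1$. Also $E_1(y)\to y^\beta$.

By \eqref{wE1} and \eqref{pointwise}, every subsequence has a further subsequence along which $\bw$ converges to some $\bw_*$. The convergence is weak in $H^1$ locally away from $L$. It holds in $C^2$ away from the wall, up to the interface after flattening it, and $\nabla q$ converges locally uniformly there. Since $\sum_i2^{-2\beta i}<\infty$, the limit belongs to the space $V$ of the cap. Because of the factor $1/\lambda$ in $\cD_i$, it vanishes on $\Sigma$. Thus $\bv_*+\bw_*$ solves the reduced problem for the cap, with the no-slip condition $\bu={\bf e}_x$ on $\Sigma$. It is smooth up to $\Sigma\setminus L$ by the regularity theory for the Dirichlet problem \cite[Chapter IV]{Ga}.

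The difference of two such limits lies in $V$, vanishes on $\Sigma$, and solves the homogeneous problem. We test it with its approximations from the proof of Lemma \ref{dense}, which also vanish on $\Sigma$, and conclude that it is zero. Hence
$$N(y)\to N_{\rm out}(y;\theta_1)\quad\text{locally uniformly in }(0,1],$$
and the limit depends on neither $\theta_0$ nor the subsequence.

{\bf Step II. The inner limit.}
We dilate the meridian plane by $1/\lambda$. By \eqref{fix} and \eqref{T},
$$\|\bn-z\cos\theta_0\|_{2,y}\le C|\Ca|(y/\lambda)^\beta .$$
So the dilated interface converges locally in $C^3$ to the ray $\phi=\theta_0$. The equations converge to the planar Stokes equations with slip length one, for both values of $d$. The dilated $\bv$ converges to $\nabla^\perp\big(\chi(R)\,rF^0_j(\phi,\cot\theta_0)\big)$, and $E_1(\lambda Y)\to\min(Y,1/Y)^\beta$.

As the slip length is now fixed, Lemma \ref{local} gives compactness in $C^2$ away from the corner, up to the wall. By \eqref{wE1}, every limit $\bw_*$ of the dilated remainders satisfies
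$$\int\big(|\nabla\bw_*|^2+r^{-2}|\bw_*|^2\big)\,dx\,dy+\int_{\{y=0\}}|\bw_*|^2\,dx<\infty,$$
the integrals being taken over the fluid and the wetted wall. The difference of two limits solves the homogeneous problem. We cut off its stream function near $r=0$ and near $r=\infty$, as in the proof of Lemma \ref{dense}, and use the result as a test field. This shows that the difference is zero. Thus the limit of the derivative of $Y\mapsto\lambda N(\lambda Y)$ is uniquely determined. The additive constant is fixed by the bound $|\lambda N(\lambda Y)|\le C/Y$ from \eqref{crudeN}. Hence
$$\lambda N(\lambda Y)\to N_{\rm in}(Y;\theta_0)\quad\text{locally uniformly in }(0,\infty),$$
and the limit depends on neither $\theta_1$ nor $d$.

{\bf Step III. The intermediate scales.}
Write
$$\mathcal W=\mathbf 1_{\{y\ge\lambda\}}\Big(1+\Ca\frac{f_2}f(\Theta)\Big)+\mathcal R .$$
By \eqref{Ntheta} with $n=2$ and \eqref{thth}, $|\mathcal R|\le CE_2$. From \eqref{dg},
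\begin{equation}\label{split}
\frac{g(\app)-g(\theta_0)}{\Ca}-\ln\frac1\lambda=\Ca\int_\lambda^1\frac{f_2}f(\Theta)\,\frac{dy}y+\int_0^1\mathcal R\,\frac{dy}y .
\end{equation}
By \eqref{dg} and \eqref{W1}, $\Ca=\dot\Theta/f(\Theta)+O(|\Ca|E_1)$ on $[\lambda,1]$. So the first term on the right tends to $\int_{\theta_0}^{\theta_1}f_2/f^2$.

Let $K>1$. The part of the last integral outside $[\lambda/K,K\lambda]\cup[1/K,1]$ is at most $CK^{-\beta}+C\Ca^2\ln(1/\lambda)$ in absolute value, and $\Ca^2\ln(1/\lambda)\to0$. On the two intervals we pass to the limit by Steps I and II. Letting $K\to\infty$ afterwards, we see that \eqref{split} tends to $Q_{\rm in}(\theta_0)+Q_{\rm out}(\theta_1)$, where
\begin{equation}\label{Q}
\begin{aligned}
Q_{\rm in}(\theta)&=\int_0^\infty\Big(\frac{YN_{\rm in}(Y;\theta)}{f(\theta)\sin\theta}-\mathbf 1_{\{Y\ge1\}}\Big)\frac{dY}Y-\int_{\pi/2}^\theta\frac{f_2}{f^2},\\
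Q_{\rm out}(\theta)&=\int_0^1\Big(\frac{y\rho^mN_{\rm out}(y;\theta)}{f(\theta)\sin\theta}-1\Big)\frac{dy}y+\int_{\pi/2}^\theta\frac{f_2}{f^2}.
\end{aligned}
\end{equation}
These integrals converge absolutely, because the bound $|\mathcal R|\le CE_2$ passes to the limit.
\end{proof}

\appendix
\section{Proof of Proposition \ref{key}}

Let $\bw\in V$. The meridian section of $\Omega_j\cap\{|x-X|+y<1/2\}$ is a bi-Lipschitz image of a triangle, and $1/2\le\rho\le1$ on it. There $\bw$ has a stream function $\psi\in H^2$. It is continuous up to the boundary and constant on the wall and on $\Gamma$. These two sides meet at the corner, so we can normalize $\psi$ to vanish on both. We begin with an inequality of Korn type.

\begin{lemma}\label{korn}
For $\bw\in V$ and $i\ge0$,
$$\cD_i(\bw)+\int_{(\Gamma\cup\Sigma)\cap\overline{Z_i}}\frac{|\bw|^2}{\bar r}\le C\Big(\int_{Z_i}|e(\bw)|^2+\frac1\lambda\int_{\Sigma\cap\partial Z_i}|\bw|^2\Big).$$
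For $i\ge1$, also $\int_{Z_i}r^{-4}\psi^2\le C\cD_i(\bw)$. Here $C$ depends only on $d$ and $\delta$.
\end{lemma}

\begin{proof}
We use Korn's inequality in the following form. On a bounded John domain, the $H^1$ distance from $\bw$ to the rigid motions is at most $C\|e(\bw)\|_{L^2}$, where $C$ depends only on the dimension, the John constant and the diameter \cite{ADM,DRS}. This inequality, and also the trace and Poincar\'e inequalities, hold uniformly on uniformly bi-Lipschitz images of a fixed bounded convex domain. The shear $(x,z)\mapsto(x-X,z)$ is bi-Lipschitz, with a constant depending only on $\delta$.

Let $i\ge1$. The shear maps the meridian section of $Z_i\cap\Omega_j$ onto $2^{-i}$ times a fixed trapezoid, with one side on the wall and one on the interface. We rescale to unit size and let $(c_1-c_3y,c_2+c_3x)$ be the nearest planar rigid motion. Since $w_y=0$ on the wall, the trace inequality gives $|c_2|+|c_3|\le C\|e(\bw)\|_{L^2}$. Since $\bw\cdot\nu=0$ and $|\nu_x|\ge\sin\delta$ on $\Gamma$, it then gives the same bound for $|c_1|$. So $\|\bw\|_{H^1}\le C\|e(\bw)\|_{L^2}$ on the rescaled section. The bounds for the traces and for $\psi$ follow from the trace and Poincar\'e inequalities. If $d=3$, both $|\nabla\bw|^2$ and $|e(\bw)|^2$ exceed their planar counterparts by the same term $w_y^2/\rho^2$. Scaling back proves the lemma for $i\ge1$.

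For $i=0$, we cut $Z_0\cap\Omega_j$ into the pieces on which $l<|x-X|<l+1$, $l=0,1,\dots$. Up to translation, the shear maps each piece onto one of two fixed convex domains in $\mathbb R^d$. Each piece borders on a section of the wall of length at least $1/2$. On it we apply Korn's inequality in $\mathbb R^d$ and control the rigid motion by the wall integral, using $\lambda\le1$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{dense}]
By Lemma \ref{korn}, $\sum_i\cD_i(\bw)<\infty$. For small $s>0$, replace $\psi$ by $\chi(r/s)\psi$. The square of the $H^1$ norm of the change is bounded by a tail of this series, so it tends to zero with $s$.

Next, the flux of $\bw$ through the cross-sections is constant for large $x$ and for large $-x$. It is zero because $\bw\in L^2$. We multiply $\bw$ by a cut-off function which varies only where $l<|x|<l+1$. We then restore the divergence by Bogovski\u{\i}'s operator on these cylinders \cite[Section III.3]{Ga} and average over the symmetry group. The change tends to zero in $H^1$ as $l\to\infty$.
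\end{proof}

We also need the following local estimate.

\begin{lemma}\label{local}
Let a graph $x=X(z)$ of class $C^{3,\alpha}$ pass through the center of the unit ball of $\mathbb R^d$. Let $\bw\in H^1$ be divergence free and tangent to the graph; if $M=0$, it is defined on one side only. Suppose that
$$\int2\mu\,e(\bw):e(\bphi)=\int{\bf f}\cdot\bphi+\int_{\{x=X\}}{\bf b}\cdot\bphi$$
for all fields $\bphi$ of the same kind which vanish near the unit sphere. Then there is a pressure $q$ such that, on each side of the graph in a smaller concentric ball,
$$\|\bw\|_{C^{2,\alpha}}+\|\nabla q\|_{C^\alpha}\le C\big(\|\bw\|_{H^1}+\|{\bf f}\|_{C^\alpha}+\|{\bf b}\|_{C^{1,\alpha}}\big).$$
The norms on the right are taken in the unit ball, that of ${\bf f}$ on each side separately. The constant and the smaller radius depend on $d,M,\alpha$ and $\|X\|_{C^{3,\alpha}}$. The same estimate holds in the interior of a fluid, and at a smooth wall with Navier's condition for a fixed slip length.
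\end{lemma}

\begin{proof}
This is the Schauder theory of Agmon, Douglis and Nirenberg \cite[\S\S9--11]{ADN}, and we check that it applies. We flatten the graph by the shear and transform $\bw$ by the Piola transform, which preserves the constraints. Tangential difference quotients then give $\bw\in H^2$ and $q\in H^1$ locally on each side, as in \cite{SS}. The pressure minus its mean is bounded in $L^2$ on each side by means of Bogovski\u{\i}'s operator.

After reflecting one side onto the other, we have two Stokes systems in a half-ball. They are coupled by $2d$ boundary conditions, which prescribe $\jump{\bw}$, $\bw\cdot\nu$ and the tangential part of $\jump{\sigma}\nu$. For $M=0$ there is one system with $d$ conditions. The complementing condition requires that the homogeneous problem with frozen coefficients have no nontrivial decaying solution with nonzero tangential frequency. For such a solution, integration by parts in the normal variable produces no boundary term and gives $e(\bw)=0$. Hence $\bw=0$, and then $q=0$. Finally, Navier's condition differs from the case $M=0$ by a term of lower order.
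\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
Write $\epsilon_i=E(2^{-i})$.

{\bf Step I. Existence.}
The part of $Z_i$ in $\{|x|<x_0\}$ has volume at most $C4^{-i}$. It meets $\Gamma\cup\Sigma$ in a set of area at most $C2^{-i}$. By \eqref{data},
\begin{equation}\label{celldata}
\int_{Z_i}\bar r^2|{\bf f}|^2+\int_{\Gamma\cap\overline{Z_i}}\bar r|{\bf b}|^2+\int_{\Sigma\cap\overline{Z_i}}\min(\bar r,\lambda)|{\bf h}|^2\le C\epsilon_i^2 .
\end{equation}
By Lemma \ref{korn}, $a(\bphi,\bphi)$ is comparable to $\sum_i\cD_i(\bphi)$, and the right side of \eqref{weak} is at most $C\sum_i\epsilon_i\cD_i(\bphi)^{1/2}$. Since $\sum_i\epsilon_i^2<\infty$, the Lax--Milgram lemma gives a unique solution. By averaging over the symmetry group, \eqref{weak} also holds for test fields that are not symmetric. De Rham's theorem then gives a pressure $q$ in each fluid.

{\bf Step II. Local energy estimates.}
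We use a weighted form of the energy iteration in \cite{BLL,DLTZ}. Fix $l\ge0$, let $0<\beta\le1/2$, and put $\omega_i=2^{-3\beta|i-l|}$. By smoothing a piecewise linear function of $\ln r$ and exponentiating, we find a weight $\omega=\omega(r)$ which is constant on $Z_0$ and satisfies
$$C^{-1}\omega_i\le\omega\le C\omega_i\ \text{ on }Z_i,\qquad r|\nabla\omega|+r^2|\nabla^2\omega|\le C\beta\omega .$$
Here $C$ depends only on $\delta$. Let
$$\bphi=\omega\bw+\rho^{-m}\psi\,\nabla^\perp\omega .$$
Outside $Z_0$ this field has stream function $\omega\psi$. On $\Gamma\cup\Sigma$ it equals $\omega\bw$. Moreover,
$$r^{-1}|\bphi-\omega\bw|+|\nabla\bphi-\omega\nabla\bw|\le C\beta\omega\big(r^{-1}|\bw|+r^{-2}|\psi|\big)$$
outside $Z_0$, and the left side vanishes on $Z_0$. By Lemma \ref{korn}, $\bphi\in V$. We use $\bphi$ in \eqref{weak}. Lemma \ref{korn} and \eqref{celldata} give
$$\sum_i\omega_i\cD_i(\bw)\le C_1\beta\sum_i\omega_i\cD_i(\bw)+C\sum_i\omega_i\epsilon_i\cD_i(\bw)^{1/2},$$
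with $C_1=C_1(d,M,\delta)$. All the sums are finite. We now fix $\beta$ so that $C_1\beta\le1/2$. Since $\epsilon_i\le2^{\beta|i-l|}\epsilon_l$, the Cauchy--Schwarz inequality yields
$$\cD_l(\bw)\le C\sum_i\omega_i\epsilon_i^2\le C\epsilon_l^2\sum_i2^{-\beta|i-l|}\le C\epsilon_l^2 .$$
This is \eqref{energy}.

{\bf Step III. Pointwise estimates.}
Let $P$ satisfy $|x|\le Ky$, so that $\bar r$ is comparable to $y$. The ball of radius $3y/4$ about $P$ does not meet the wall, and it meets a bounded number of the sets $Z_i$. If $d=3$ and $y$ is small, it subtends an angle $O(y)$ about the axis. By symmetry and \eqref{energy}, the integral of $|\nabla\bw|^2+y^{-2}|\bw|^2$ over its fluid part is at most $C_Ky^{d-2}E(y)^2$.

After dilation by $1/y$, the interface is a graph with bounded $C^{3,\alpha}$ norm, because $\bn\in\cG$. We cover the ball of radius $y/2$ by a bounded number of small balls and apply Lemma \ref{local} in each. With \eqref{data}, this gives \eqref{pointwise}.

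In particular, $\|\nabla_zN_\bw\|_{0,y}\le CE(y)/y^2$. Since $N_\bw$ vanishes on the axis,
$$|N_\bw(y)|\le C\int_y^1\frac{E(s)}{s^2}\,ds\le CE(y)\,y^{-\beta}\int_y^1s^{\beta-2}\,ds\le\frac{CE(y)}y .$$
This proves \eqref{Nw}.
\end{proof}

\end{document}
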